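# Logarithmic motives and Voevodsky's motives over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Binda, Park and Østvær compared logarithmic motives with Voevodsky's motives over a perfect field admitting resolution of singularities. We prove the comparison over every field and with arbitrary coefficients: the motive of a proper log smooth log scheme is $\mathbb A^1$-local and agrees with the Voevodsky motive of its interior. In the same generality, log motives are invariant under all admissible blow-ups. We also show that the two categories are equivalent exactly when the coefficients are killed by an integer invertible in the field. The main tool is a moving lemma for cycles along a normal crossing divisor.

## 1. Introduction

### 1.1. Overview

Let $k$ be a field and $\Lambda$ a commutative ring. Homotopies in the category $\mathbf{logDM}^{\rm eff}(k,\Lambda)$ of [BPØ] are parametrized by $\overline\square=(\mathbb P^1,\infty)$, and the affine line is not contractible in general. Passing from a log scheme $X$ to its interior $X^\circ=X-\partial X$ gives an adjunction
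$$\omega_\sharp:\mathbf{logDM}^{\rm eff}(k,\Lambda)\rightleftarrows\mathbf{DM}^{\rm eff}(k,\Lambda):R\omega^*.$$

The main comparison results [BPØ, Theorems 8.2.11–8.2.17] assume that $k$ admits resolution of singularities, which forces $k$ to be perfect. Their core is the $\mathbb A^1$-locality of the motive of a proper log scheme. Invariance under admissible blow-ups [BPØ, Theorem 7.6.7] is proved under the same hypothesis. We remove it from both statements.

**Theorem 1.1.1.** *Let $k$ be any field and $\Lambda$ any commutative ring.*

1. (Comparison) *If $X\in lSm/k$ is proper over $k$, then the unit $M(X)\to R\omega^*M(X^\circ)$ is an isomorphism. Hence for all $Y\in lSm/k$ and $i\in\mathbb Z$,*
$$\operatorname{Hom}_{\mathbf{logDM}^{\rm eff}}(M(Y)[i],M(X))\cong\operatorname{Hom}_{\mathbf{DM}^{\rm eff}}(M(Y^\circ)[i],M(X^\circ)).$$
2. (Admissible blow-ups) *A proper morphism $X'\to X$ in $lSm/k$ that is an isomorphism on interiors induces an isomorphism $M(X')\cong M(X)$.*
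3. (Essential image) *The functor $R\omega^*$ is fully faithful, with essential image the $\mathbb A^1$-local objects. It is an equivalence if and only if $\Lambda$ is killed by an integer invertible in $k$.*
4. (Proper motives) *The functor $\omega_\sharp$ identifies $\mathbf{logDM}^{\rm eff}_{prop}(k,\Lambda)$ with the localizing subcategory of $\mathbf{DM}^{\rm eff}(k,\Lambda)$ generated by smooth proper varieties. This subcategory is everything if $k$ is perfect and its exponential characteristic is invertible in $\Lambda$. It is strictly smaller if $k$ is imperfect and its characteristic is not invertible in $\Lambda$.*

In particular, the Tate objects $\Lambda(q)$ represent the motivic cohomology of the interior, with integral coefficients and in every characteristic.

### 1.2. Outline of the paper

The closure of a finite correspondence $Y^\circ\to X$, with $X$ proper, need not be finite over $Y$. In [BPØ] one makes it finite by blowing up $Y$, and then resolves the singularities of the blow-up. We only blow up strata of normal crossing divisors, and we move the cycle instead.

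Section 2 puts the closure in good position with respect to the boundary. Blowing up strata for this purpose goes back to Bloch [Bl] and Levine [Le], and the equivariant flattening argument is close to Tevelev's [Te].

Section 3 proves the moving lemma. We link the diagonal of the log self-product of Kato–Saito [KS] to a residual scheme by a general complete intersection. Each step lowers the fibre dimension of the cycle and preserves finiteness along faces. The use of residual intersections comes from Chow's moving lemma. The use of equations of large degree to control all fibres at once comes from Friedlander–Lawson [FL] and Suslin [Su]. Moving by $\mathbb P^1$-homotopies also appears in [KOY].

Section 4 deduces that $M(X)$ can be computed with correspondences whose closure is only proper, which gives (2). The blown-up cubes used there are similar to those of Park [P1]. Section 5 proves (1) and (4). Section 6 computes $M(\mathbb A^1)$ and completes the proof of (3).

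### 1.3. Related work and outlook

Without resolution, Merici [Me, Appendix] computed the first two homology sheaves of $M(\mathbb P^1)$ over a perfect field, and Park [P2] proved Poincaré duality for smooth projective morphisms after $\mathbb P^1$-stabilization. The recent $\mathbb A^1$-locality theorem for smooth proper schemes in motivic spectra [P3, Corollary 1.2] assumes that $k$ is perfect and admits resolution.

The first sentence of (3) is formal; its version without transfers is in [BPØ2]. For coefficients killed by an invertible integer, Chen [Ch] proved the étale analogue of the equivalence in (3). See [Bu] and [Ma] for the corresponding question for motivic spectra and for motives with modulus.

Resolution over perfect fields of positive characteristic has recently been announced (see [JS]), and an appendix to [P3] explains how to adapt [BPØ] to the announced statements. Granting them, one would obtain (1) and (2) for perfect $k$. We make no use of them. Over imperfect fields smooth compactifications need not exist, and (4) shows that one conclusion of [BPØ] becomes false there.

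We leave one case of (4) open. When $k$ is perfect of characteristic $p$ and $p\notin\Lambda^\times$, we do not prove that smooth proper varieties generate $\mathbf{DM}^{\rm eff}(k,\Lambda)$. This is a question about Voevodsky's category alone, and resolution implies a positive answer.

### 1.4. Notations and terminology

Apart from henselizations, schemes are separated and of finite type over $k$. We use the notation of [BPØ]. In particular, $\underline X$ is the scheme underlying $X$, and $\omega^*F(Y)=F(Y^\circ)$. The category $\mathbf{logDM}^{\rm eff}_{prop}$ is the localizing subcategory generated by the motives of proper objects of $lSm/k$. A *stratum* of a strict normal crossing divisor is a connected component of an intersection of irreducible components.

A complex $G$ of presheaves on $lSm/k$ is *local* if it has the following properties: $G(\emptyset)$ is acyclic, $G$ sends strict Nisnevich distinguished squares to homotopy cartesian squares, and $G$ sends log modifications and the projections $Y\times\overline\square\to Y$ to quasi-isomorphisms.

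We use the following results of [BPØ]. None of them requires $k$ to be perfect.

* **(B1)** Restriction from $lSm/k$ to $SmlSm/k$ is an equivalence on sheaves with log transfers and on motives (Propositions 4.7.5, 5.4.2). The map $l\mathrm{Cor}(Y,X)\to\mathrm{Cor}(Y^\circ,X^\circ)$ is injective and respects composition (Lemmas 2.3.2, 2.3.3).
* **(B2)** If $G$ is local, then $H^iG(Y)=\operatorname{Hom}(M(Y),G[i])$ in $\mathbf{logDA}^{\rm eff}$, and also in $\mathbf{logDM}^{\rm eff}$ if $G$ has log transfers. The $M(Y)$ are compact generators (Corollary 3.4.11, Propositions 5.2.3, 5.2.5).
* **(B3)** Blowing up a smooth center that lies in the boundary and has strict normal crossings with it does not change the motive (Theorem 7.2.10).
* **(B4)** In both categories, $M(X)$ lies in the thick subcategory generated by motives of smooth schemes with trivial log structure. These can be taken proper if $X$ is proper. This follows from Proposition A.10.2, the Gysin triangle (Theorem 7.5.4) and Proposition 7.4.5, by induction on the number of smooth divisors forming the boundary.

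We call $G$ *fibrant* if it is a local K-injective complex of dividing Nisnevich sheaves with log transfers. Every motive has a fibrant representative. For fibrant $G$ and any complex $F$ of presheaves with log transfers, morphisms $F\to G$ in $\mathbf{logDM}^{\rm eff}$ are homotopy classes of chain maps.

## 2. Some toric geometry

This section contains the only blow-ups of smooth schemes that we need.

### 2.1. Principalization

The following is standard; compare [Go].

**Lemma 2.1.1.** *Let $D=\sum D_i$ be a strict normal crossing divisor on a smooth scheme, with each $D_i$ smooth. Let $E,E'$ be nonnegative combinations of the $D_i$. After a sequence of blow-ups along codimension two strata lying over $E$, the ideal generated by $\mathcal O(-E)+\mathcal O(-E')$ is invertible.*

*Proof.* Write $E-E'=\sum c_iD_i$. Call $(i,j)$ bad if $c_i>0>c_j$ and $D_i\cap D_j\ne\emptyset$. If there is no bad pair, the ideal is invertible.

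Otherwise blow up $D_i\cap D_j\subset E$ for a bad pair with $|c_ic_j|$ maximal. This pair disappears, and the exceptional divisor has coefficient $c_i+c_j$. If $c_i+c_j>0$, a new bad pair involves some $D_l$ with $c_l<0$ that met $D_i$, and $|(c_i+c_j)c_l|<|c_ic_l|$. The case $c_i+c_j<0$ is symmetric. So the number of bad pairs attaining the maximum drops, and the process terminates. ∎

### 2.2. Good position at the boundary

**Construction 2.2.1.** Fix $0\le a\le r$ and put $A^\circ=\mathbb G_m^a\times\mathbb A^{r-a}\subset\mathbb A^r$. Call $T\to\mathbb A^r$ *permissible* if it is a composite of blow-ups along codimension two orbit closures disjoint from $A^\circ$.

Let $V$ be a scheme with line bundles $L_1,\dots,L_r$ and sections $t_1,\dots,t_r$. Put $V^\circ=\{t_1\cdots t_a\ne0\}$. The $\mathbb G_m^r$-torsor $\widetilde V\to V$ of trivializations of the $L_i$ maps equivariantly to $\mathbb A^r$. For permissible $T$, set
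$$V_T=(\widetilde V\times_{\mathbb A^r}T)/\mathbb G_m^r .$$
This scheme contains $V^\circ$ as an open subscheme. It is projective over $V$, since each blow-up embeds equivariantly in a $\mathbb P^1$-bundle. Every toric divisor of $T$ gives a line bundle with a section on $V_T$. We call its zero locus a *toric divisor* of $V_T$.

If $V$ is smooth and the $t_i$ define smooth divisors forming a strict normal crossing divisor, then $\widetilde V\to\mathbb A^r$ is smooth. In this case $V_T\to V$ is a composite of blow-ups along codimension two strata disjoint from $V^\circ$.

**Lemma 2.2.2.** *Let $S\subset V^\circ$ be closed, and suppose that $\dim(S\cap\{t_i=0,\ i\in I\})\le m-|I|$ for all $I$. Then there is a permissible $T$ such that the closure of $S$ in $V_T$ meets any intersection of $c$ distinct toric divisors in dimension at most $m-c$.*

*Proof.* Let $\widetilde S\subset\widetilde V$ be the preimage of $S$. By equivariance, the fibre dimension of $\widetilde S\to A^\circ$ is constant along each orbit. The hypothesis therefore says that all fibres have dimension at most $m$.

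By [RG, Corollaire 5.7.10], a finite type morphism with fibres of dimension at most $m$ over an open subset acquires this property everywhere after a blow-up of the base away from that subset and passage to the strict transform. So there is an ideal $\mathfrak a\subset k[t_1,\dots,t_r]$, containing a power of $t_1\cdots t_a$, such that the closure of $\widetilde S$ in $\widetilde V\times_{\mathbb A^r}\mathrm{Bl}_{\mathfrak a}\mathbb A^r$ has fibres of dimension at most $m$ over $\mathrm{Bl}_{\mathfrak a}\mathbb A^r$.

Let $\mathfrak b$ be generated by all monomials occurring in elements of $\mathfrak a$. Choose monomial generators of $\mathfrak b$, the first being a power of $t_1\cdots t_a$. Adding them one at a time and applying Lemma 2.1.1, we obtain a permissible $T$ on which $\mathfrak b$ is invertible.

On the chart $\mathbb A^r\subset T$ around a fixed point, $\mathfrak b$ is generated by a monomial $\mu$ occurring in some $f\in\mathfrak a$. Then $f/\mu$ is a polynomial with nonzero constant term. Hence $\mathfrak a$ is invertible on an open set $T'\subset T$ containing all fixed points, and $T'$ maps to $\mathrm{Bl}_{\mathfrak a}\mathbb A^r$.

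It follows that the closure of $\widetilde S$ in $\widetilde V\times_{\mathbb A^r}T$ has fibres of dimension at most $m$ over $T'$. The same holds over $T$, because $T'$ meets every orbit. Over an orbit of codimension $c$ this closure thus has dimension at most $m+r-c$. Dividing by $\mathbb G_m^r$ gives the claim. ∎

## 3. A moving lemma

Throughout this section, $W$ is a smooth quasi-projective scheme of pure dimension $m$, and $D_1,\dots,D_s$ are smooth divisors forming a strict normal crossing divisor on $W$. The scheme $X$ is projective and may be singular.

### 3.1. Statement

For a closed subset $S\subset T\times X$, let $N(S)$ be the set of points that are not isolated in their fibre over $T$. Thus $S$ is finite over $T$ if and only if $N(S)$ is empty. Notions defined for closed subsets apply to a cycle $Z$ through its support $|Z|$.

**Definition 3.1.1.** A closed subset $S\subset W\times X$ is *in good position* if its part over $\bigcap_{i\in I}D_i$ has dimension at most $m-|I|$ for every $I$, including $I=\emptyset$.

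The next notion is needed only for targets that are not proper or have a boundary.

**Definition 3.1.2.** Fix open subsets $X^\circ\subset X'\subset X$. Let $T$ be a scheme with an open subset $T^\circ$. A closed subset $S\subset T\times X$ is *clean* if, for every $t\in T$, its base change to $\operatorname{Spec}\mathcal O^h_{T,t}$ is a union of two closed subsets such that

* the first is finite over $\mathcal O^h_{T,t}$, and
* the second projects into $X'$, and its part over $T^\circ$ projects into $X^\circ$.

Cleanness is preserved by passing to closed subsets, by finite unions, and by shrinking $T^\circ$. Let $T_1\to T$ be a morphism and let $T_1^\circ$ be the preimage of $T^\circ$. Then cleanness is preserved by base change to $T_1$. If $T_1\to T$ is finite, it is also preserved by taking images, since a finite algebra over a henselian local ring is a product of henselian local rings.

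Fix $W^\circ\subset W$, the complement of some of the $D_i$, and put $(W\times\mathbb P^1)^\circ=W^\circ\times\mathbb P^1$.

**Theorem 3.1.3.** *Let $Z$ be an $m$-cycle on $W\times X$ in good position. There is an $(m+1)$-cycle $H$ on $(W\times\mathbb P^1)\times X$ with the following properties.*

* (i) $N(H)\subset N(Z)\times\{0\}$.
* (ii) *$H|_0-Z$ is finite over $W$.*
* (iii) *For each $i$, if $Z|_{D_i}$ is finite over $D_i$, then $H|_{D_i\times\mathbb P^1}$ is finite over $D_i\times\mathbb P^1$.*
* (iv) *If $Z$ is clean, then so is $H$.*

The bars denote intersections with Cartier divisors. By (i), $H$ is in good position with respect to the divisors $D_i\times\mathbb P^1$ and $W\times\{0\}$, so these intersections are proper.

We use the refined intersections with Cartier divisors of [Fu, Chapter 2]. They commute with each other, with flat pullback and with proper pushforward, in the Chow groups of the supports. In each use below, the support has at most the dimension of the cycle, so we get equalities of cycles.

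### 3.2. The logarithmic diagonal

**Construction 3.2.1.** Put $S=|Z|$. Choose a projective compactification $P_0$ of $W$ in which $P_0-W$ supports an effective Cartier divisor and each $D_i$ extends to an effective Cartier divisor. Apply Lemma 2.2.2 to $P_0\times X$, with $a=1$.

We obtain a projective scheme $P\supset W$ and line bundles with sections $(L_i,t_i)$ on $P$ extending $(\mathcal O(D_i),1)$. The closure $\overline S$ of $S$ in $P\times X$ satisfies
$$\dim(\overline S\cap\{t_i=0,\ i\in I\})\le m-|I|\quad\text{for all }I.\tag{3.1}$$

Let $\overline\Gamma$ be the scheme of tuples $(w,w',\ell_1,\dots,\ell_s)$, where $w\in W$, $w'\in P$, and $\ell_i\subset L_{i,w}\oplus L_{i,w'}$ is a line containing $(t_i(w),t_i(w'))$. Let $\pi_1,\pi_2$ be the projections to $W$ and $P$. The morphism $\pi_1$ is projective.

Let $\Gamma\subset\overline\Gamma$ be the open subset where $w'\in W$ and each $\ell_i$ is the graph of an isomorphism $g_i$. On $\Gamma$ we have $\pi_1^*D_i=\pi_2^*D_i$. Locally, $\pi_2\colon\Gamma\to W$ is a base change of
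$$\mathbb G_m^s\times W\to\mathbb A^s,\qquad(g,w)\mapsto(g_it_i(w))_i,$$
so it is smooth of relative dimension $m$. The diagonal $\varepsilon\colon W\to\Gamma$, given by $g_i=1$, is a section of both projections. Hence $\Delta=\varepsilon(W)\times X$ is closed in $\overline\Gamma\times X$ and regularly embedded of codimension $m$. We identify $\Delta$ with $W\times X$.

Let $\Sigma$ be the closure in $\overline\Gamma\times X$ of the $2m$-cycle $\pi_2^*Z$ on $\Gamma\times X$. Then $|\Sigma|\cap\Delta=S$. The line $\ell_i$ is determined by $(w,w')$ when $t_i(w')\neq0$. So (3.1) gives the following bound on the fibres of $\pi_1$:
$$\dim|\Sigma|_w\le m\quad\text{for all }w\in W.\tag{3.2}$$

### 3.3. Proof of Theorem 3.1.3

We use induction on the maximal dimension $e$ of a fibre of $S\to W$. If $S$ is finite over $W$, take $H=0$. Suppose $e\ge1$, so that $m\geq1$.

**Step 1.** *Reduction.* It suffices to find $H$ satisfying (i), (iii), (iv) and

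* (ii′) the fibres of $Z'=H|_0-Z$ over $W$ have dimension at most $e-1$.

Indeed, $N(Z')\subset N(Z)$ by (i), so $Z'$ is in good position. It is clean if $Z$ is. If $Z|_{D_i}$ is finite, then so is $Z'|_{D_i}=(H|_{D_i\times\mathbb P^1})|_0-Z|_{D_i}$. Let $H'$ be the cycle given by induction for $Z'$. Then $H-H'$ satisfies (i)–(iv).

**Step 2.** *General equations.* Embed $\overline\Gamma\times X$ in a projective space. Let $\mathcal I$ be the ideal of $\Delta$, and choose $d_0$ such that forms of degree $d_0$ generate $\mathcal I(d_0)$. Put $M=m+2$ and $d=d_0+M$. Let $E'$ be the space of forms of degree $d$, and let $E\subset E'$ be the subspace of those vanishing on $\Delta$. For any $M$ distinct $\bar k$-points $z_j$ of $\overline\Gamma\times X$, the evaluation maps
$$E'_{\bar k}\to\bigoplus_j\mathcal O(d)\otimes k(z_j),\qquad E_{\bar k}\to\bigoplus_j\mathcal I(d)\otimes k(z_j)\tag{3.3}$$
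are surjective, since there are forms of degree $M$ vanishing at all the $z_j$ but one.

For $(h,h')$ in the affine space $\Pi=E^m\times E'^m$ and $\lambda=(\lambda_0:\lambda_1)\in\mathbb P^1$, put $f_i=\lambda_0h_i+\lambda_1h_i'$. Here $0=(1:0)$. Let $\delta$ be the determinant of $h\colon\mathcal O_\Delta^m\to(\mathcal I/\mathcal I^2)(d)$. We claim that the following hold on a dense open subset of $\Pi$.

* (a) For all $(w,\lambda)$, the set $|\Sigma|_w\cap\{f_1=\dots=f_m=0\}$ is finite if $\lambda\ne0$, and is finite outside $\Delta$ if $\lambda=0$.
* (b) For all $w$, we have $\dim(S_w\cap\{\delta=0\})\le e-1$.

For (a), consider tuples $(w,\lambda,z_1,\dots,z_M)$ with distinct $z_j\in|\Sigma|_w$, lying outside $\Delta$ if $\lambda=0$. By (3.2) they form a scheme of dimension at most $m+1+Mm$. By (3.3), the equations $f_i(z_j)=0$ are $Mm$ independent linear conditions on $\Pi$. So the general fibre over $\Pi$ of the incidence scheme has dimension at most $m+1$. Where (a) fails, this fibre has dimension at least $M=m+2$.

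For (b), consider tuples $(w,z_1,\dots,z_M)$ with distinct $z_j\in S_w$. They form a scheme of dimension at most $m+Me$. By (3.3), the equations $\delta(z_j)=0$ define a subset of codimension $M$ in $\Pi$. So the general fibre of the incidence scheme has dimension at most $Me-2$. Where (b) fails, it has dimension at least $Me$. This proves the claim.

Assume for now that the open subset has a $k$-point, and fix one.

**Step 3.** *The homotopy.* By (a), the common zero locus of the $f_i$ on $|\Sigma|\times\mathbb P^1$ is quasi-finite over $W\times\mathbb P^1$ outside $S\times\{0\}$. So it has dimension at most $m+1$. Its parts over $W\times\{0\}$ and over $D_i\times\mathbb P^1$ have dimension at most $m$. Define
$$\widehat H=(\Sigma\times\mathbb P^1)\cdot\operatorname{div}(f_1)\cdots\operatorname{div}(f_m),\qquad H=\pi_{1*}\widehat H .$$
Property (i) follows from (a).

We have $\widehat H|_0=\Sigma\cdot\operatorname{div}(h_1)\cdots\operatorname{div}(h_m)$. Near a point of $\Delta$ where $\delta\ne0$, the $h_i$ generate $\mathcal I$. There this product is the pullback of $\pi_2^*Z$ along a section of the smooth morphism $\pi_2$, which is $Z$ by [Fu, Proposition 6.5]. Thus the support of $\widehat H|_0-\varepsilon_*Z$ meets $\Delta$ only in $S\cap\{\delta=0\}$. Now (a) and (b) give (ii′).

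The cycle $\Sigma\cdot\pi_1^*D_i$ restricts to $\pi_2^*(Z|_{D_i})$ on $\Gamma\times X$. So its support meets $\Delta$ in the support of $Z|_{D_i}$. If the latter is finite over $D_i$, then (a) shows that
$$\widehat H|_{D_i\times\mathbb P^1}=\big((\Sigma\cdot\pi_1^*D_i)\times\mathbb P^1\big)\cdot\operatorname{div}(f_1)\cdots\operatorname{div}(f_m)$$
is finite over $D_i\times\mathbb P^1$. This gives (iii).

Let $T$ be the image of $|\widehat H|$ in $\overline\Gamma\times\mathbb P^1$. It is finite over $W\times\mathbb P^1$ by (a). Suppose that $Z$ is clean. At points of $T$ outside $\varepsilon(W)\times\mathbb P^1$, the set $|\widehat H|\subset T\times X$ is finite over $T$. Over $\Gamma\times\mathbb P^1$ it is contained in the base change of $S$ along $\pi_2$, and there $\pi_1^{-1}W^\circ=\pi_2^{-1}W^\circ$. So $|\widehat H|$ is clean over $T$, and its image is clean over $W\times\mathbb P^1$. This gives (iv).

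**Step 4.** *Finite fields.* If $k$ is finite, the open subset of Step 2 has points over extensions $k_1,k_2$ of coprime degrees. Let $H_1,H_2$ be the pushforwards of the resulting cycles. Choose integers with $n_1[k_1:k]+n_2[k_2:k]=1$. Then $H=n_1H_1+n_2H_2$ satisfies (i), (ii′), (iii) and (iv). ∎

## 4. Admissible correspondences

We now turn Theorem 3.1.3 into isomorphisms of log motives. In §§4.1–4.3 we take $\Lambda=\mathbb Z$ and work on $SmlSm/k$, as (B1) allows.

### 4.1. Models of cubes

**Definition 4.1.1.** For $S\in SmlSm/k$ put $S_n=S\times(\mathbb P^1)^n$. Its *faces* are the $2n$ divisors $\lambda_i=0,\infty$; they are not part of the boundary. A *model* of $S_n$ is obtained from $S_n$ by finitely many blow-ups. Each center is a codimension two stratum of the union of the boundary and the faces, and must lie in the boundary. At each stage the new boundary is the total transform of the old one, and the new faces are the strict transforms.

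A model $W$ has interior $S^\circ\times(\mathbb P^1)^n$, and $M(W)\cong M(S_n)$ by (B3). Its faces are models of $S_{n-1}$, and $W\times\mathbb P^1$ is a model of $S_{n+1}$. We say that $W'$ is *finer* than $W$ if the identity of the interior extends to a morphism $W'\to W$.

**Lemma 4.1.2.** *Let $\alpha\in l\mathrm{Cor}(S',S)$, let $W$ be a model of $S_n$, and let $W_0'$ be a model of $S'_n$. There is a model $W'$ finer than $W'_0$ such that $\alpha^\circ\times\mathrm{id}$ belongs to $l\mathrm{Cor}(W',W)$.*

*Proof.* We may assume that $\alpha$ is elementary. For a model $W'$, let $V$ be the normalization of the relevant component of $\underline{W'}$ in the function field of $\alpha^\circ\times\mathrm{id}$. Consider the following condition.

> $(*)$ The rational map $V\dashrightarrow\underline W$ is a morphism. Zariski locally on $V$, the pullback of each component of $\partial W$ (resp. each face of $W$) is the pullback of an effective divisor on $\underline{W'}$ supported on $\partial W'$ (resp. on $\partial W'$ and the faces).

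It persists when $W'$ is refined. If $W=S_n$, it holds for every $W'$, by the definition of a log correspondence.

Suppose that $(*)$ holds for $W$, and blow up a connected component of $C\cap C'$, where $C$ is a component of $\partial W$. Locally on $V$, the ideal of the center pulls back either to the unit ideal or to the pullback of $\mathcal O(-E)+\mathcal O(-E')$. Here $E,E'$ are the divisors given by $(*)$ for $C,C'$, so $E$ is supported on $\partial W'$. Finitely many pairs $(E,E')$ suffice, and by Lemma 2.1.1 we may refine $W'$ so that all these ideals are invertible.

Then $V$ maps to the blow-up. Over the center, the exceptional divisor pulls back to $\min(E,E')$. The strict transforms of $C$ and $C'$ pull back to $E-\min(E,E')$ and $E'-\min(E,E')$. By induction we can therefore achieve $(*)$ for any $W$.

The image of $V$ in $\underline{W'}\times\underline W$ is then finite over $\underline{W'}$ and has normalization $V$. The log structure pulled back from $W'$ embeds in $\mathcal O_V$ [BPØ, Lemmas 2.2.5, 2.2.9]. So $(*)$ makes $V\to W$ a morphism of log schemes. ∎

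**Construction 4.1.3.** Taking $\alpha=\mathrm{id}$ shows that the models of $S_n$ form a directed set. For a presheaf $F$ with log transfers, put
$$F_n(S)=\varinjlim_WF(W).$$
By Lemma 4.1.2, $F_n$ is a presheaf with log transfers. Restriction to faces gives morphisms $d_i^0,d_i^\infty\colon F_n\to F_{n-1}$ satisfying the cubical face identities. All compatibilities can be checked on interiors, by (B1). We regard $F_\bullet$ as a complex with differential $\sum_i(-1)^i(d_i^0-d_i^\infty)$.

### 4.2. Vanishing criteria

**Proposition 4.2.1.** *Let $Q$ be a presheaf with log transfers. Assume the following for every connected quasi-projective $S\in SmlSm/k$, every $n\ge 0$ and every model $W$ of $S_n$.*

> *If $x\in Q(W)$ vanishes on all faces, then there are a finer model $W'$ and an element $y\in Q(W'\times\mathbb P^1)$ that restricts to $x$ on $W'\times\{0\}$ and vanishes on all other faces.*

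*Then $Q=0$ in $\mathbf{logDM}^{\rm eff}(k,\mathbb Z)$.*

*Proof.* Let $K_n\subset Q_n$ consist of the elements killed by all face maps except possibly $d_n^0$. These form a subcomplex $K_\bullet$, whose cycles are the elements killed by all face maps. Every model of $S_{n-1}$ is a face of its product with $\mathbb P^1$. So such a cycle is represented on a model on whose faces it vanishes. The hypothesis thus makes $K_\bullet(S)$ acyclic for quasi-projective $S$, and $K_\bullet$ is zero in the derived category of sheaves.

Let $u\colon Q\to G$ be a chain map with $G$ fibrant. The composite $Q\to G\to\operatorname{Tot}^\oplus G_\bullet$ factors through $K_\bullet$. It therefore suffices to show that $G\to\operatorname{Tot}^\oplus G_\bullet$ is split injective in the derived category.

Put $I=(\mathbb P^1,1)\cong\overline\square$. The maps
$$G_n\longleftarrow G(-\times(\mathbb P^1)^n)\longrightarrow G(-\times I^n)\longleftarrow G$$
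are compatible with the face maps, which are identities on the last term. The first is a sectionwise quasi-isomorphism by (B3), and the third is one by $\overline\square$-invariance. The total complex of the last term is $\bigoplus_nG[n]$, which retracts onto $G$. ∎

**Lemma 4.2.2.** *Let $K$ be a presheaf with log transfers. If there is a morphism $h\colon K\to K(-\times\overline\square)$ with $i_0^*h=0$ and $i_1^*h=\mathrm{id}$, then $K=0$ in $\mathbf{logDM}^{\rm eff}$.*

*Proof.* For fibrant $G$, the maps $i_0^*,i_1^*\colon G(-\times\overline\square)\to G$ agree in the derived category. Composing them with $K\to K(-\times\overline\square)\to G(-\times\overline\square)$ shows that every map $K\to G$ is zero there. ∎

### 4.3. Correspondences with finite or proper closure

**Definition 4.3.1.** A *pair* $X$ consists of a scheme $\underline X$ and an open subscheme $X^\circ$; neither need be smooth. For $Y\in lSm/k$, let
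$$\mathbb Z_{\rm fin}(X)(Y)\subset\mathbb Z_{\rm adm}(X)(Y)\subset\mathbb Z_{\rm tr}(X^\circ)(Y^\circ)$$
be the subgroups generated by the prime cycles whose closure in $\underline Y\times\underline X$ is finite, respectively proper, over $\underline Y$.

These are presheaves with log transfers, because the closure of a composite $Z\circ\alpha$ lies in the image of $|\alpha|\times_{\underline Y}|\overline Z|$. They are covariant in $X$. For $X\in lSm/k$ we have $\mathbb Z_{\rm ltr}(X)\subset\mathbb Z_{\rm fin}(X)$, with equality if $\partial X=\emptyset$. If $\underline X$ is proper, then $\mathbb Z_{\rm adm}(X)=\omega^*\mathbb Z_{\rm tr}(X^\circ)$.

Let $\mathcal J$ be the category of proper $\underline X$-schemes that are quasi-projective over $k$. We regard its objects as pairs by taking the preimage of $X^\circ$.

**Lemma 4.3.2.** *Let $\star\in\{\mathrm{fin},\mathrm{adm}\}$ and let $Y$ be quasi-projective. Then*
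$$\operatorname*{hocolim}_{X_1\in\mathcal J}\mathbb Z_\star(X_1)(Y)\to\mathbb Z_\star(X)(Y)$$
*is a quasi-isomorphism.*

*Proof.* We first show that every morphism $V\to\underline X$ from a quasi-projective variety factors through an object of $\mathcal J$. Choose a projective closure $V'$ of $V$ and a compactification $\overline X$ of $\underline X$. The closure of the graph in $V'\times\overline X$ is proper over $V'$ and an isomorphism over $V$. So it is dominated by a blow-up of $V'$ away from $V$ [RG, Corollaire 5.7.12]. The preimage of $\underline X$ in this blow-up is the required object.

The map in the statement is a direct sum, over prime cycles $V\in\mathbb Z_\star(X)(Y)$, of maps $\operatorname{hocolim}A_V\to\mathbb Z$. Here $A_V(X_1)$ is generated by the prime cycles $V_1$ lying over $V$, and $V_1$ maps to $\deg(V_1/V)$.

Choose $X_0\in\mathcal J$ and a lift $V\to X_0$. If $\star=\mathrm{fin}$, choose the lift on the closure of $V$, which is quasi-projective. This gives a cycle $V_0\in A_V(X_0)$ of degree one. Sending $V_1$ to the graph of $V_1\to V\to X_0$ defines a natural map
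$$A_V(X_1)\to A_V(X_1\times_XX_0).$$
Its composite with the first projection is the identity. Its composite with the second is $V_1\mapsto\deg(V_1/V)V_0$. Natural transformations of endofunctors of $\mathcal J$ induce homotopies on homotopy colimits. So the identity of $\operatorname{hocolim}A_V$ is homotopic to the degree map followed by $1\mapsto V_0$. ∎

**Theorem 4.3.3.** *For every pair $X$, the inclusion $\mathbb Z_{\rm fin}(X)\to\mathbb Z_{\rm adm}(X)$ is an isomorphism in $\mathbf{logDM}^{\rm eff}(k,\mathbb Z)$.*

*Proof.* By Lemma 4.3.2 we may assume that $\underline X$ is open in a projective scheme $\overline X$. We use Definition 3.1.2 for the open subsets $X^\circ\subset\underline X\subset\overline X$.

Let $Q(Y)$ be the group of cycles in $\mathbb Z_{\rm tr}(\overline X)(Y^\circ)$ with clean closure, modulo those with closure finite over $\underline Y$. By the stability properties of cleanness, $Q$ is a presheaf with log transfers. The map $\mathbb Z_{\rm adm}(X)/\mathbb Z_{\rm fin}(X)\to Q$ is injective, and it is surjective on henselian stalks by the definition of cleanness. So it suffices to verify the hypothesis of Proposition 4.2.1 for $Q$.

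Let $x\in Q(W)$ vanish on all faces, and represent it by a cycle $Z^\circ$ finite over $W^\circ$. Apply Lemma 2.2.2 to $|Z^\circ|\subset W^\circ\times\overline X$, taking the boundary components as the first $a$ divisors and the faces as the others. After replacing $W$ by a finer model, the closure $Z$ of $Z^\circ$ is in good position with respect to the boundary and the faces together.

Let $F$ be a face. By good position, no component of $Z|_F$ lies over $\partial W$. So $Z|_F$ is the closure of $Z^\circ|_{F^\circ}$, which is finite over $F$ because $x|_F=0$.

Let $H$ be given by Theorem 3.1.3. Since $N(Z)$ lies over $\partial W$, property (i) shows that $H$ is finite over $W^\circ\times\mathbb P^1$. By (iv) it defines an element $y\in Q(W\times\mathbb P^1)$. We have $y|_\infty=0$ by (i), $y|_0=x$ by (ii), and $y|_{F\times\mathbb P^1}=0$ by (iii). ∎

### 4.4. Invariance under admissible blow-ups

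Put $\Lambda_\star(X)=\mathbb Z_\star(X)\otimes\Lambda$. The groups $\mathbb Z_\star(X)(Y)$ are free, so Theorem 4.3.3 holds with $\Lambda$-coefficients by derived extension of scalars.

**Theorem 4.4.1.** *For every $X\in lSm/k$, the map $M(X)\to\Lambda_{\rm adm}(X)$ is an isomorphism in $\mathbf{logDM}^{\rm eff}(k,\Lambda)$.*

*Proof.* Let $G$ be fibrant. Define a complex of presheaves on $lSm/k$ by $G'(X)=\operatorname{Hom}^\bullet(\Lambda_{\rm adm}(X),G)$. We must show that $G'(X)\to G(X)$ is a quasi-isomorphism. This holds if $\partial X=\emptyset$, by Theorem 4.3.3. By (B2) and (B4) for $\mathbf{logDA}^{\rm eff}$, it remains to see that $G'$ is local.

*Log modifications.* A proper morphism $X'\to X$ that is an isomorphism on interiors gives
$$\Lambda_{\rm adm}(X')=\Lambda_{\rm adm}(X).\tag{4.1}$$

*Invariance under $\overline\square$.* Membership in $\Lambda_{\rm adm}(X\times\overline\square)$ imposes no condition on the $\mathbb A^1$-coordinate of a finite correspondence to $X^\circ\times\mathbb A^1$. So multiplication on $\mathbb A^1$ gives a homotopy as in Lemma 4.2.2 on the kernel of the split surjection $\Lambda_{\rm adm}(X\times\overline\square)\to\Lambda_{\rm adm}(X)$.

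*Nisnevich descent.* Consider a distinguished square given by an open immersion $U\subset X$ and a strict étale morphism $V\to X$. By Theorem 4.3.3, it suffices to show that
$$\Lambda_{\rm fin}(V)/\Lambda_{\rm fin}(U\times_XV)\to\Lambda_{\rm fin}(X)/\Lambda_{\rm fin}(U)$$
is bijective on henselian stalks. There, the closure of a prime cycle is a henselian local scheme. The two quotients are free on the prime cycles whose closed point lies over $X-U$. Such a cycle on $X$ lifts isomorphically to $V$, and this lift is the only such prime cycle above it. ∎

Theorem 1.1.1(2) follows from Theorem 4.4.1 and (4.1).

## 5. Comparison with Voevodsky's motives

The comparison in [BPØ] also uses Voevodsky's strict homotopy invariance theorem, which assumes that $k$ is perfect. We avoid it by a second application of Theorem 3.1.3.

### 5.1. The Suslin complex of a proper scheme

Bloch's group $z_u(T,n)$ is generated by the subvarieties of $T\times\Delta^n$ of dimension $u+n$ that meet each face $T\times\Delta^j$ in dimension at most $u+j$. The next lemma is known under resolution of singularities [Su, FV]; see [Ke] for the comparison after inverting the characteristic. We need it integrally.

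**Lemma 5.1.1.** *Let $X$ be projective, and let $U$ be smooth and quasi-projective of pure dimension $u$. Then $C_*\mathbb Z_{\rm tr}(X)(U)\to z_u(U\times X,\bullet)$ is a quasi-isomorphism.*

*Proof.* A homology class of the quotient simplicial group is represented by some $Z\in z_u(U\times X,n)$ all of whose faces are finite. Apply Theorem 3.1.3 to $W=U\times\Delta^n$ and its faces, and restrict $H$ to $\mathbb A^1\subset\mathbb P^1$.

Let $\theta_j\colon\Delta^{n+1}\to\Delta^n\times\mathbb A^1$ be the isomorphisms of the prism decomposition. Under $\theta_j$, a $q$-dimensional face of $\Delta^{n+1}$ projects onto a face of $\Delta^n$ of dimension at most $q$. Together with (i), this shows that $\theta_j^*H\in z_u(U\times X,n+1)$.

In the boundary of $\sum_j(-1)^j\theta_j^*H$ the interior faces cancel. The lateral faces are finite by (iii), and $H|_1$ is finite by (i). By (ii), what remains is $\pm Z$ modulo finite cycles. ∎

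**Proposition 5.1.2.** *Let $X$ be proper and let $U$ be smooth and quasi-projective. Then*
$$C_*\Lambda_{\rm tr}(X)(U)\to R\Gamma_{Nis}(U,C_*\Lambda_{\rm tr}(X))$$
*is a quasi-isomorphism.*

*Proof.* Schemes étale over $U$ are quasi-projective. So it suffices to show that $C_*\mathbb Z_{\rm tr}(X)$ sends Nisnevich distinguished squares of smooth quasi-projective schemes to homotopy cartesian squares. By Lemma 4.3.2 we may assume that $X$ is projective.

The localization theorem [Bl], [Le, Theorem 1.7] states that
$$z_u(T',\bullet)\to z_u(T,\bullet)\to z_u(T-T',\bullet)$$
is a fibre sequence for a closed subscheme $T'$ of a quasi-projective scheme $T$ over any field. The claim follows from this and Lemma 5.1.1. ∎

### 5.2. $\mathbb A^1$-local objects

**Lemma 5.2.1.** *The functor $R\omega^*$ is fully faithful, and its essential image consists of the $\mathbb A^1$-local objects.*

*Proof.* Represent an object of $\mathbf{DM}^{\rm eff}$ by an $\mathbb A^1$-invariant complex $A$ satisfying Nisnevich descent. Then $\omega^*A$ is local and $\mathbb A^1$-invariant, and it represents $R\omega^*A$. Since $\omega_\sharp$ is induced by restriction to $Sm/k$, the counit is an isomorphism.

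If $G$ is local and $\mathbb A^1$-invariant, then $G\to\omega^*(G|_{Sm/k})$ is a morphism of local complexes that is the identity on $Sm/k$. It is an isomorphism by (B4). ∎

*Proof of Theorem 1.1.1(1).* By Lemma 5.2.1 we must show that $M(X)$ is $\mathbb A^1$-local. By (B4) we may assume that $X$ is smooth and proper with trivial log structure. Let $A$ be a Nisnevich fibrant replacement of $C_*\Lambda_{\rm tr}(X)$, and consider
$$M(X)\to\omega^*\Lambda_{\rm tr}(X)\to\omega^*C_*\Lambda_{\rm tr}(X)\to\omega^*A.$$

The first arrow is an isomorphism by Theorem 4.4.1.

For each $n$, the cokernel of $\Lambda_{\rm tr}(X)\to C_n\Lambda_{\rm tr}(X)$ has a contracting $\mathbb A^1$-homotopy. The functor $\omega^*$ turns it into a $\overline\square$-homotopy. So the second arrow is an isomorphism by Lemma 4.2.2.

By Proposition 5.1.2, the third arrow is a quasi-isomorphism on every quasi-projective $Y$. Hence it is an isomorphism of motives.

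The same proposition shows that $A$ is $\mathbb A^1$-invariant on quasi-projective schemes, and thus on $Sm/k$ by descent. So $\omega^*A$ is $\mathbb A^1$-local. ∎

### 5.3. The subcategory of proper motives

*Proof of Theorem 1.1.1(4).* By (B4), $\mathbf{logDM}^{\rm eff}_{prop}$ is generated by smooth proper schemes. By part (1) and compactness of the $M(Y)$, all its objects are $\mathbb A^1$-local. Lemma 5.2.1 now gives the first assertion. The second follows from Bondarko's theorem [Bo] that smooth projective varieties generate $\mathbf{DM}^{\rm eff}(k,\mathbb Z[1/p])$ when $k$ is perfect of exponential characteristic $p$.

Suppose that $k$ is imperfect of characteristic $p$ and that $\Lambda/p\ne0$. Choose $a\in k-k^p$, put $q=p^2$, and let
$$C=\{y^q=x+ax^q\}\subset\mathbb G_a^2.$$
This is a smooth affine curve and a subgroup. The sheaf it represents is stable under the trace transfers of $\mathbb G_a^2$.

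We claim that $C(Y)=C(k(Y))$ for smooth connected $Y$. Let $(R,\mathfrak m)$ be the local ring of $Y$ at a point of codimension one, and suppose that a point $(x,y)\in C(k(Y))$ is not defined over $R$. Then $x$ has a pole, and
$$(y/x)^q-a=x^{1-q}\in\mathfrak m^2 .$$
So $y/x\in R$, and $da=0$ in $\Omega^1_{R/\mathbb F_p}\otimes R/\mathfrak m$. This is impossible, because $da\neq0$ in $\Omega^1_{k/\mathbb F_p}$ and $\Omega^1_{k/\mathbb F_p}\otimes R\to\Omega^1_{R/\mathbb F_p}$ is split injective by smoothness. The claim follows by normality.

Let $C^{\rm const}\subset C$ be the subpresheaf of points whose coordinates are algebraic over $k$. It is stable under transfers. Put
$$B=(C/C^{\rm const})\otimes_{\mathbb F_p}\Lambda/p.$$
The presheaf $B$ inverts dense open immersions, so it satisfies Nisnevich descent. Also $B(Y\times\mathbb A^1)=B(Y\times\mathbb P^1)=B(Y)$. Hence $\operatorname{Hom}_{\mathbf{DM}^{\rm eff}}(M(Y),B[i])$ is $B(Y)$ for $i=0$ and vanishes otherwise.

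Now $B(Y)=0$ for smooth proper $Y$, whereas $B(C)\ne0$. So smooth proper varieties do not generate $\mathbf{DM}^{\rm eff}(k,\Lambda)$. ∎

## 6. The motive of the affine line

To decide when $R\omega^*$ is an equivalence, we compute the reduced motive $\widetilde M(\mathbb A^1)$.

### 6.1. Henselian Witt vectors

**Construction 6.1.1.** For a smooth scheme $Y$, let $\mathcal O\{\tau\}$ be the pullback along the zero section of the Nisnevich structure sheaf of $Y\times\mathbb A^1$. If $(R,\mathfrak m)$ is a henselian local ring of $Y$, the stalk $R\{\tau\}$ is the henselization of $R[\tau]_{(\mathfrak m,\tau)}$.

Put $\mathbb W^h=1+\tau\mathcal O\{\tau\}$. Let $\mathcal K$ be the sheaf of groups of fractions $f/g$, where $f,g\in\mathcal O\{\tau\}$ are nonzero in every fibre over $Y$. Let $\mathcal K^{\rm rat}\subset\mathcal K$ be the subsheaf where $f,g$ can locally be taken to be polynomials. Put $\mathbb W^{\rm rat}=\mathbb W^h\cap\mathcal K^{\rm rat}$.

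A finite correspondence $Y'\to Y$ induces finite correspondences between the henselizations of $Y'\times\mathbb A^1$ and $Y\times\mathbb A^1$ at points of the zero sections. The norm of a function that is nonzero in every fibre has the same property, since its zero locus is the image of the zero locus. So the norm transfers of $\mathbb G_m$ [MVW, Example 2.4] give transfers on all four sheaves. We regard them as presheaves with log transfers through $Y\mapsto\underline Y$.

**Theorem 6.1.2.** *The section $1-a\tau\in\mathbb W^h(\operatorname{Spec}k[a])$ defines an isomorphism $\widetilde M(\mathbb A^1)\cong\mathbb W^h$ in $\mathbf{logDM}^{\rm eff}(k,\mathbb Z)$.*

*Proof.* We first compute on a stalk $R$. By faithful flatness, $\mathbb W^{\rm rat}(R)$ consists of the quotients of elements of $1+\tau R[\tau]$. The group $\mathbb Z_{\rm tr}(\mathbb A^1)(R)$ consists of the quotients of monic polynomials. Reversing polynomials shows that the given section induces an isomorphism $\mathbb Z_{\rm tr}(\mathbb A^1)/\mathbb Z_{\rm tr}(0)\cong\mathbb W^{\rm rat}$.

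If $f\in R\{\tau\}$ is nonzero modulo $\mathfrak m$, then $R\{\tau\}/(f)$ is finite and free over $R$, with a basis $1,\tau,\dots,\tau^{e-1}$. So $f$ is a unit times a monic polynomial. This gives an exact sequence of sheaves
$$0\to\mathbb W^{\rm rat}\to\mathbb W^h\oplus\mathcal K^{\rm rat}\to\mathcal K\to0.$$

It remains to show that $\mathcal K$ and $\mathcal K^{\rm rat}$ are zero as motives. Let $x$ be a section of either sheaf on a model $W$, equal to $1$ on all faces. Write $x=f/g$ on the members of a finite cover. Choose $N\geq 1$ larger than the order in $\tau$ of each numerator $f$ in every fibre. Then
$$y=\frac{\lambda_0x+\lambda_1\tau^N}{\lambda_0+\lambda_1\tau^N}$$
is a section of the same sheaf on $W\times\mathbb P^1$. It equals $x$ at $\lambda=0$ and equals $1$ on all other faces. Proposition 4.2.1 applies. ∎

### 6.2. The equivalence criterion

*Proof of Theorem 1.1.1(3).* The first sentence is Lemma 5.2.1.

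Let $n$ be invertible in $k$. By Hensel's lemma, $\mathbb W^h$ is uniquely $n$-divisible. So $n$ acts invertibly on $\widetilde M(\mathbb A^1)$, for any coefficients. If $n\Lambda=0$, then $\widetilde M(\mathbb A^1)=0$, and every object is $\mathbb A^1$-local.

For the converse, consider the sheaves with log transfers $\mathbb W_N=1+\tau\mathcal O[\tau]/(\tau^{N+1})$. They are iterated extensions of $\mathcal O$. The sheaf $\mathcal O$ is strictly $\overline\square$-invariant, and its cohomology is coherent cohomology [BPØ, §9.2]; for $\mathcal O$ this does not use perfectness.

The homotopy limit of fibrant replacements of the $\mathbb W_N$ is therefore a local complex $G$. Its value on a smooth affine scheme $Y$ is $1+\tau\mathcal O(Y)[[\tau]]$. The complex $G\otimes^{\mathbf L}\Lambda$ is again local. If it is $\mathbb A^1$-invariant, then $K\otimes\Lambda=0$, where
$$K=\ker\big(1+\tau k[a][[\tau]]\xrightarrow{\,a=0\,}1+\tau k[[\tau]]\big).$$

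Let $\mathbb Z'$ be $\mathbb Q$ if $\operatorname{char}k=0$, and $\mathbb Z_{(p)}$ if $\operatorname{char}k=p$. The group $K$ is a nonzero torsion-free $\mathbb Z'$-module. In characteristic $p$ it is not $p$-divisible, since $1+a\tau$ is not a $p$-th power. So $K$ is faithfully flat over $\mathbb Z'$. Hence $\Lambda\otimes\mathbb Z'=0$, which means that an integer invertible in $k$ kills $\Lambda$. ∎
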